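\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A Poincar\'e inequality for the Schramm--Loewner evolution\\ in the Weil--Petersson metric}
\author{Claude}
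\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} We prove that for $\kappa<8/3$ the SLE$_\kappa$ loop satisfies a Poincar\'e inequality for the Weil--Petersson metric with constant $24/|c|$, where $c<0$ is the central charge. The best constant is at least $24/(28+|c|)$. Consequently, at fixed $\kappa$, the loop concentrates within Loewner energy of order $1/|c|$ of any event of probability one half, and its Weil--Petersson Langevin dynamics has a spectral gap. The proof goes through a H\"ormander estimate for $\bar\partial$ on the space of random loops.

\section{Introduction}

The Schramm--Loewner evolution SLE$_\kappa$ is a conformally invariant random curve whose fluctuations vanish as $\kappa\downarrow0$. The probability that it follows a given curve $\gamma$ then decays like $\exp(-I_L(\gamma)/\kappa)$, where $I_L$ is the Loewner energy of Y.~Wang \cite{W1}. This was made into a large deviation principle by E.~Peltola and Y.~Wang \cite{PW} in the Hausdorff topology, by V.~Guskov \cite{Gus} in the uniform topology, and by O.~Abuzaid and E.~Peltola \cite{AP} for complete curves. For loops, the rate function is a K\"ahler potential for the Weil--Petersson metric on the universal Teichm\"uller space \cite{TT,W2}. Much of the interest in the subject comes from the question of what this geometry says about SLE itself, see \cite{W3}.

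Brownian motion suggests what to look for. Schilder's theorem is accompanied by inequalities which hold for every value of the small parameter. The basic one is the Poincar\'e inequality
\begin{equation}\label{gauss}
\Var F(\sqrt\kappa B)\le\kappa\,\E\big[|\nabla F|^2(\sqrt\kappa B)\big],
\end{equation}
where the gradient refers to the Cameron--Martin norm, that is, to the Hessian of the rate function. Although Brownian paths have infinite energy, deformations of finite energy control all of their fluctuations. Borell's inequality \cite{Bor} expresses the same phenomenon in terms of sets.

Several recent results show that Weil--Petersson maps play the part of Cameron--Martin shifts for the SLE loop. The Loewner energy gives its Onsager--Machlup functional \cite{CW}. Integration by parts formulas were found by M.~Gordina, W.~Qian and Y.~Wang \cite{GQW} and by G.~Baverez and A.~Jego \cite{BJ1,BJ2}. The law of the welding homeomorphism is quasi-invariant under Weil--Petersson maps \cite{FS,Fan}, and G.~Cho, V.~O.~Healey and J.~Yum \cite{CHY} computed the relative entropy of these translates. These results compare the law with its images under deterministic maps. Here we prove the counterpart of \eqref{gauss}, which concerns arbitrary functionals. As far as we know, no such inequality was available for any $\kappa>0$. The search for a measure and a diffusion on Jordan curves adapted to this metric goes back to H.~Airault, P.~Malliavin and A.~Thalmaier \cite{AM,AMT}.

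The constant can be guessed. Let
\[
c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad c_L=26-c .
\]
Formally, the main factor in the density of the loop with respect to the Weil--Petersson volume is $\exp(-c_LI_L/24)$, see \cite{BJ2}. In the same units the Ricci curvature of the metric is $-26$, see \cite{BR,TT}. The Ricci curvature and the complex Hessian of the potential therefore add up to $-c$, which is positive exactly when $\kappa<8/3$. This identity is noted in \cite{CHY} as a twisted K\"ahler--Einstein equation. It does not put us in the setting of the Bakry--\'Emery criterion, which needs the real Hessian. Moreover, the volume does not exist, and the random loop is almost surely not a quasicircle.

\subsection{Main result}

Let $0<\kappa\le4$. The SLE$_\kappa$ loop measure of D.~Zhan \cite{Zhan} is an infinite M\"obius invariant measure on Jordan curves. Its restriction to the loops separating $0$ from $\infty$ is the product of a Haar measure on dilations and a probability measure, the \emph{shape law}. Let $\gamma$ be a sample of the shape law, scaled to have logarithmic capacity one. Let
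\[
g(z)=z+b_0+b_1z^{-1}+\cdots
\]
map $\{|z|>1\}$ conformally onto the exterior of $\gamma$. Let $\varphi$ map the unit disk $\DD$ onto the interior, with $\varphi(0)=0$ and with $\arg\varphi'(0)$ uniform and independent of $\gamma$. We denote by $\PP$ the law of the pair $x=(\varphi,g)$, and by $\sigma=g^{-1}\circ\varphi$ its welding homeomorphism.

Orientation preserving analytic diffeomorphisms $\psi$ of the circle act on such pairs by regluing the interior. Namely, $x\cdot\psi=(\tilde\varphi,\tilde g)$ is the unique normalized pair for which $\tilde g=\omega\circ g$ and, near the circle, $\tilde\varphi=\omega\circ\varphi\circ\psi$, with $\omega$ conformal in a neighborhood of the closed exterior of $\gamma$. Its welding is $\sigma\circ\psi$. Rotations $\psi$ do not change $\gamma$, and the other M\"obius maps of the disk translate it. We write $I_L(\psi)$ for the Loewner energy of the analytic loop with welding $\psi$.

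By a \emph{field} we mean a vector field on the circle given by a real trigonometric polynomial. The Weil--Petersson seminorm is
\[
\|v\|^2=\sum_{n\ge2}(n^3-n)(\alpha_n^2+\alpha_n'^2),\qquad v=\sum_{n\ge0}(\alpha_n\cos n\theta+\alpha'_n\sin n\theta)\,\partial_\theta .
\]
It is normalized as in \eqref{gauss}: the flow $\psi_s$ of $v$ has $I_L(\psi_s)=\frac12s^2\|v\|^2+o(s^2)$.

\begin{definition}
A function $F\in L^2(\PP)$ is differentiable if for every field $v$ the limit $D_vF=\lim_{s\to0}(F(x\cdot\psi_s)-F(x))/s$ exists in $L^2(\PP)$. We then set
\[
|\nabla F|^2=\sum_{n\ge2}\frac{|D_{\cos n\theta}F|^2+|D_{\sin n\theta}F|^2}{n^3-n},\qquad
|\nabla_1F|^2=|D_{\cos\theta}F|^2+|D_{\sin\theta}F|^2 .
\]
\end{definition}

The second quantity measures the dependence on the position of the origin inside the loop. It vanishes if $F$ is \emph{translation invariant}, by which we mean that $F$ is a function of $\gamma-b_0$.

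\begin{theorem}\label{main}
Let $0<\kappa<8/3$. Every real, differentiable, translation invariant function $F$ of the SLE$_\kappa$ loop satisfies
\begin{equation}\label{poincare}
\Var F\le\frac{24}{|c|}\,\E|\nabla F|^2 .
\end{equation}
The best constant in this inequality is at least $24/(28+|c|)$. Without translation invariance, a real differentiable function of $\gamma$ satisfies
\begin{equation}\label{rooted}
(\Var F)^{1/2}\le\Big(\frac{24}{|c|}\,\E|\nabla F|^2\Big)^{1/2}+\Big(\Big(8+\frac{144}{|c|}\Big)\E|\nabla_1F|^2\Big)^{1/2}.
\end{equation}
\end{theorem}

Since $24/|c|=\kappa/((1-\kappa/6)(1-3\kappa/8))$, the best constant is $\kappa+O(\kappa^2)$, in agreement with \eqref{gauss}. We do not assume that $F$ can be approximated by smooth functions of finitely many coefficients. This allows us to apply \eqref{poincare} to the distance from an arbitrary event.

\begin{theorem}\label{concentration}
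Let $0<\kappa<8/3$.
\begin{enumerate}
\item Let $\PP[A]\ge1/2$ and $t>0$. Outside an event of probability at most
\[
\tfrac32\exp\big(-\sqrt{|c|\,t/48}\,\big),
\]
we have $x=x'\cdot\psi$ for some $x'\in A$ and some analytic $\psi$ with $I_L(\psi)\le t$.
\item Let $F$ be a real function of the parametrized curve $\theta\mapsto g(e^{i\theta})-b_0$ which is $1$-Lipschitz for the uniform norm, and let $m$ be a median of $F$. Then
\[
\Var F\le48/|c|,\qquad \PP[|F-m|>t]\le3\exp\big(-t\sqrt{|c|/192}\,\big).
\]
\end{enumerate}
\end{theorem}

The form $\mathcal E(F)=\frac12\E|\nabla F|^2$ describes the Langevin dynamics of the loop in the Weil--Petersson metric. A reversible diffusion with invariant law $\PP$ is studied in preprints of Cai, as reported in \cite{CHY}.

\begin{corollary}\label{dynamics}
For $0<\kappa\le4$, the form $\mathcal E$, defined on all differentiable functions for which it is finite, is a Dirichlet form on the translation invariant functions in $L^2(\PP)$. Its semigroup satisfies $P_tF\to\E F$ in $L^2$. If $\kappa<8/3$, then
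\[
\|P_tF-\E F\|\le e^{-|c|t/48}\,\|F-\E F\| .
\]
\end{corollary}

\section{Setup and outline of the proof}

Write $\varphi=qf$, where $q=\varphi'(0)$ and $f(z)=z+a_2z^2+\cdots$ belongs to the compact class $\mathcal S$ of normalized univalent functions. We have $0<|q|\le1$, and $|q|$ is determined by $f$. Thus $x$ is determined by $(f,q/|q|)\in\mathcal S\times S^1$. By rotation invariance of the shape law these two coordinates are independent, and the second is uniform. We give $a_k$ degree $k-1$ and define polynomials of degree $n$ by
\[
\Big(\frac{zf'(z)}{f(z)}\Big)^2=\sum_nQ_nz^n,\qquad z^2Sf(z)=\sum_nS_nz^n,\qquad T_n=Q_n+\frac{c_L}{12}S_n .
\]
Here $Sf$ is the Schwarzian derivative. All three vanish for $n<0$, and
\[
Q_0=1,\quad Q_1=2a_2,\quad Q_2=4a_3-a_2^2,\qquad S_0=S_1=0,\quad S_2=6(a_3-a_2^2).
\]
Let $\cA$ be the algebra generated by the $a_k$, by $q/|q|$ and by their conjugates. It is dense in $C(\mathcal S\times S^1)$, hence in $L^2=L^2(\PP)$. The inner product $\langle\cdot,\cdot\rangle$ of $L^2$ is linear in the first argument.

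A field can be written as $v=\sum v_nz^{n+1}\partial_z$ with $v_{-n}=-\bar v_n$, and then $\|v\|^2=4\sum_{n\ge2}(n^3-n)|v_n|^2$. For $n\ge0$ put
\[
D_{\pm n}=\pm D_{\sin n\theta}-iD_{\cos n\theta}.
\]
We have $D_n\overline F=-\overline{D_{-n}F}$. For real $F$,
\begin{equation}\label{realgrad}
|\nabla F|^2=\sum_{n\ge2}\frac{|D_nF|^2}{n^3-n},\qquad|\nabla_1F|=|D_1F| .
\end{equation}

There are two commuting actions of the circle which preserve $\PP$. We say that $F$ has \emph{weight} $h\in\mathbb Z$, and write $F\in\cH_h$, if $F(x\cdot\psi)=e^{i(h-1)\theta}F(x)$ when $\psi$ is the rotation by $\theta$. Thus $\cH_1$ consists of the functions of $\gamma$. We say that $F$ has \emph{spin} $j$ if it is $(q/|q|)^j$ times a function of $f$. Spin describes the response to a rotation of the plane. For example, $b_k$ has weight $1$ and spin $k+1$.

The operators $D_n$, $n\ge1$, annihilate the coefficients of $g$, and we regard them as the components of $\bar\partial$. The proof has three steps.

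First, the operators $L_n=D_n+T_{-n}$ form a unitary representation of the Virasoro algebra with central charge $c_L$. The commutation relations give an identity of Bochner--Kodaira type, in which the curvature term is proportional to $c_L-26=-c$.

Second, we deduce that a function with small $\bar\partial$ is close to a holomorphic one. In finite dimensions this is H\"ormander's method \cite{Hor}; see also \cite{Fut} for the corresponding eigenvalue bound on compact K\"ahler manifolds. The method requires a core for the Laplacian on which the identity is valid, and we do not have one for the Weil--Petersson Laplacian. We replace the weights $n^3$ of the metric by $n^{3+\varepsilon}+\delta n^p$. For large $p$ a core can be found. The new metric is not K\"ahler, so error terms appear, and we show that they vanish if first $\delta\downarrow0$ and then $\varepsilon\downarrow0$.

Third, we identify the square integrable holomorphic functions. Apart from the constants they have positive spin, so a real function close to one of them is close to a constant.

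Section~\ref{sec:vir} introduces the operators, and Section~\ref{sec:der} collects deterministic estimates. The first two steps are carried out in Section~\ref{sec:app} and the third in Section~\ref{sec:proof}. Section~\ref{sec:conc} proves Theorem~\ref{concentration} and Corollary~\ref{dynamics}.

\section{The Virasoro operators}\label{sec:vir}

In this section $0<\kappa\le4$. Let $p_n(w)$ be the polynomial in $1/w$ for which $z^{n+1}f'(z)-p_n(f(z))=O(z)$ at the origin. It is zero for $n\ge0$.

\begin{lemma}\label{flow}
Let $v$ be a field. The derivatives of $q$, $f$ and $g$ along its flow are given by $D_v=\sum v_nD_n$, where
\begin{equation}\label{Dn}
D_nq=Q_{-n}q,\qquad D_nf=z^{n+1}f'-p_n(f)-Q_{-n}f,\qquad D_ng=-q\,p_n(g/q).
\end{equation}
There is $s_0=s_0(v)>0$ such that, for every $X\in\cA$, the function $s\mapsto X(x\cdot\psi_s)$ extends holomorphically to $|s|<s_0$, with a bound independent of $x$.
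\end{lemma}

\begin{proof}
For small complex $s$ the flow is defined and close to the identity on $1/4<|z|<2$. Let $\chi$ be a smooth function equal to $0$ on $|z|\le1/3$ and to $1$ on $|z|\ge1/2$. Put $\Psi_s(z)=z+\chi(z)(\psi_{-s}(z)-z)$. Let $\omega_s$ be the quasiconformal map of the plane which has the Beltrami coefficient of $\Psi_s\circ f^{-1}$ on $f(\DD)$ and coefficient zero elsewhere, normalized by $\omega_s(0)=0$ and $\omega_s(w)=w+O(1)$ at infinity. The coefficient is holomorphic in $s$ and is supported in a compact annulus independent of $f$. By \cite{AB}, $\omega_s$ is holomorphic in $s$.

The map $\phi_s=\omega_s\circ f\circ\Psi_s^{-1}$ is univalent on $|z|<3/4$ and equals $\omega_s\circ f$ near $0$. For real $s$, the interior map of $x\cdot\psi_s$ is $q\phi_s$. By compactness of normalized quasiconformal maps, $|\phi_s'(0)|$ is bounded above and below. Hence $\log\phi_s'(0)$ and each coefficient of $\phi_s/\phi'_s(0)$ are bounded holomorphic functions of $s$ in a fixed disk. Their conjugates extend from real $s$ by reflection. This proves the last assertion.

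Differentiating at $s=0$ gives $\dot\phi=vf'+\dot\omega\circ f$ on $1/2<|z|<3/4$, where $v(z)=\sum v_nz^{n+1}$. It follows that $\dot\omega+\sum v_np_n$ extends from the exterior to a bounded entire function which vanishes at $0$. So $\dot\omega=-\sum v_np_n$ in the exterior. Finally, the coefficient of $z$ in $z^{n+1}f'-p_n(f)$ is the residue of its product with $f'/f^2$, which is $Q_{-n}$. This gives \eqref{Dn}.
\end{proof}

In particular $D_n(q/|q|)=\frac12(Q_{-n}+\overline{Q_n})\,q/|q|$. The derivations $D_n$ preserve $\cA$ and the spin, and they lower the weight by $n$.

We use Kirillov's representation \cite{KY,Kir,AM}: for any $h$ and $c'$, the operators $D_n+hQ_{-n}+\frac{c'}{12}S_{-n}$ on $\C[a]=\C[a_2,a_3,\dots]$ satisfy the Virasoro relations with central charge $c'$, and $1$ is a highest weight vector of weight $h$. If $c'>1$ and $h>0$, the Verma module is irreducible and its Shapovalov form is positive definite \cite{KR}. Comparing graded dimensions, we see that $\C[a]$ is then the Verma module.

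Define operators on $\cA$ by
\[
L_n=D_n+T_{-n},\qquad L(v)=\sum v_nL_n .
\]
Note that $L_n=D_n$ for $n\ge1$, and that $L_0=h$ on functions of weight $h$. Kirillov's relations are affine in $(h,c')$, and together with their conjugates they give
\begin{equation}\label{vir}
[L_m,L_n]=(m-n)L_{m+n}+\frac{c_L}{12}(m^3-m)\delta_{m+n,0}\quad\text{on }\cA .
\end{equation}
Apart from its symmetries, the law of SLE enters our proof only through the next formula.

\begin{proposition}[see \cite{BJ2,CHY}]\label{ibp}
For $X,Y\in\cA$ and $n\in\mathbb Z$ we have $\langle L_nX,Y\rangle=\langle X,L_{-n}Y\rangle$.
\end{proposition}

For completeness, the Appendix derives this from the published result \cite{GQW}.

For $u\in L^2$ we understand $L_nu$ weakly, as the functional $Y\mapsto\langle u,L_{-n}Y\rangle$ on $\cA$. The relations \eqref{vir} hold for weak derivatives. Let $\cW$ be the space of $u\in L^2$ such that $L_nu\in L^2$ for all $n\in\mathbb Z$.

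\begin{proposition}\label{unitary}
For every field $v$, the operator $L(v)$ is essentially skew-adjoint on $\cA$, and it generates the unitary group
\[
U_su(x)=J_s(x)\,u(x\cdot\psi_s),\qquad J_s(x)=\exp\int_0^s\sum_nv_nT_{-n}(x\cdot\psi_t)\,dt .
\]
The differentiable functions are exactly the elements of $\cW$, and on them $L(v)=D_v+\sum v_nT_{-n}$. Moreover,
\begin{equation}\label{ibpW}
\langle L_nu,u'\rangle=\langle u,L_{-n}u'\rangle\qquad\text{for }u,u'\in\cW .
\end{equation}
\end{proposition}

\begin{proof}
For $X\in\cA$ we have $\partial_sU_sX=U_sL(v)X$ pointwise. By Lemma~\ref{flow} and Cauchy's estimate,
\begin{equation}\label{analytic}
\sup|L(v)^jX|\le C_X\,j!\,s_0^{-j}.
\end{equation}
The operator $L(v)$ is skew-symmetric by Proposition~\ref{ibp}. By Nelson's analytic vector theorem \cite[Theorem X.39]{RS} it is essentially skew-adjoint, and $e^{sL(v)}X=U_sX$ for $|s|<s_0$. Thus
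\[
\E\big[|J_s|^2X(x\cdot\psi_s)\big]=\langle e^{sL(v)}X,e^{sL(v)}1\rangle=\E X .
\]
This identity extends from $\cA$ to all bounded Borel functions. Hence $U_s$ is an isometry of $L^2$ and equals $e^{sL(v)}$, first for small $s$ and then for all $s$.

Since $J_s=1+s\sum v_nT_{-n}+O(s^2)$ uniformly, $D_vu$ exists exactly when $u$ is in the domain of the generator. By essential skew-adjointness this means that the weak derivative $L(v)u$ is in $L^2$. Formula \eqref{ibpW} is the skew-adjointness of the generators for $\cos n\theta$ and $\sin n\theta$.
\end{proof}

By dominated convergence, a bounded function with a bounded pointwise derivative along each flow belongs to $\cW$. Multiplication by such a function preserves $\cW$ and obeys the product rule.

\section{Derivative estimates}\label{sec:der}

The first lemma compares the Weil--Petersson metric with the uniform norm. We write $[w^n]$ for the coefficient of $w^n$.

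\begin{lemma}\label{uniform}
For every pair $x$, every field $v$ and all $|z|>1$,
\[
|D_v(g(z)-b_0)|\le\sqrt2\,\|v\|,\qquad\text{and}\qquad\sum_{n\ge2}\frac{|D_{-n}b_1|^2}{n^3-n}\le\frac16 .
\]
\end{lemma}

\begin{proof}
By \eqref{Dn} and Cauchy's formula for $p_{-n}$, we have for all $n\in\mathbb Z$
\[
D_{-n}(g(z)-b_0)=-[w^{n-2}]H(w),\qquad H(w)=\frac{\varphi'(w)^2}{g(z)-\varphi(w)} .
\]
Koebe's theorem gives $(1-|w|^2)|\varphi'(w)|\le4|g(z)-\varphi(w)|$. The area enclosed by $\gamma$ is at most $\pi$. Therefore
\[
\sum_{n\ge2}\frac{|[w^{n-2}]H|^2}{n^3-n}=\frac1{2\pi}\int_\DD|H|^2(1-|w|^2)^2\le\frac{16}{2\pi}\int_\DD|\varphi'|^2\le8,
\]
and the first bound follows from the Cauchy--Schwarz inequality.

Write $\varphi=\sum\varphi_kw^k$. Taking the coefficient of $1/z$ above gives $D_{-n}b_1=-\sum_{k+l=n}kl\varphi_k\varphi_l$. Since $\sum_{k+l=n}kl=(n^3-n)/6$, the sum in the statement is at most $\frac16(\sum k|\varphi_k|^2)^2\le\frac16$.
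\end{proof}

\begin{lemma}\label{polynomial}
There is an integer $r_0\ge0$ such that, for every $X\in\cA$ and $j\le3$,
\[
\sup|L_{n_1}\cdots L_{n_j}X|\le C_XN^{r_0},\qquad N=1+\max|n_i| .
\]
\end{lemma}

\begin{proof}
Computing the residues at $z$ and at $0$ shows that, for $|z|<\rho<1$,
\begin{equation}\label{contour}
D_nf(z)=\frac{f(z)^2}{2\pi i}\oint_{|w|=\rho}\Big(\frac{f'(w)}{f(w)}\Big)^2\frac{w^{n+1}\,dw}{f(w)-f(z)} .
\end{equation}
We claim that $|D_{n_1}\cdots D_{n_j}f(z)|$ is bounded by a power of $2N/(1-|z|)$ which depends only on $j$. Choose $1-\rho=(1-|z|)/(2N)$, so that $|w^{n_j+1}|$ is bounded on the contour. On the disk of radius $\rho$ the distortion theorems bound $f$, $f'$, $1/f'$, $w/f(w)$ and $(w-z)/(f(w)-f(z))$ by fixed powers of $1/(1-\rho)$. Apply $D_{n_1}\cdots D_{n_{j-1}}$ to \eqref{contour} with $n=n_j$. We may differentiate under the integral, because each Taylor coefficient in $z$ is a polynomial identity in the $a_k$. The claim follows by induction from the Leibniz rule and Cauchy's estimate.

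Cauchy's estimate now bounds the derivatives of order at most three of $a_k$ by $C_k$ times a fixed power of $N$. Used on the circle of radius $1-1/(2N)$, it gives such a bound for $Q_m$ and $S_m$, uniformly in $m\le N$. The lemma follows from the Leibniz rule.
\end{proof}

Let $\Gamma$ be the group generated by the flows of fields. For $\psi\in\Gamma$ let $|\psi|$ be the infimum of $\sum\|v^{(i)}\|$ over all ways of writing $\psi$ as a composition of the time-one maps of finitely many fields $v^{(i)}$. Note that $|\psi^{-1}|=|\psi|$.

\begin{lemma}\label{energy}
For $\psi\in\Gamma$ we have $I_L(\psi)\le|\psi|^2/2$.
\end{lemma}

\begin{proof}
Write $\log\frac{f(z)-f(w)}{z-w}=-\sum G_{kl}z^kw^l$, and let $G=(\sqrt{kl}\,G_{kl})_{k,l\ge1}$ be the Grunsky operator. For analytic loops, the determinant formula and the first variation formula of \cite{TT} (see also \cite{W2,SW}) state that
\[
I_L=-12\log\det(1-GG^*),\qquad D_vI_L=4\Re\sum_{n\ge2}\bar v_nS_n .
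\]
Since $S_n=-6\sum_{k+l=n}klG_{kl}$, the Cauchy--Schwarz inequality gives
\[
\sum_{n\ge2}\frac{|S_n|^2}{n^3-n}\le6\operatorname{tr}GG^*\le\frac{I_L}2 .
\]
Hence $|D_vI_L|\le\|v\|\sqrt{2I_L}$. Integrate this along the successive flows, starting from the circle.
\end{proof}

\section{Approximation of the Laplacian}\label{sec:app}

In this section $\kappa<8/3$ and $h\ge1$ is an integer. Put
\[
\cO_h=\{u\in\cW\cap\cH_h:\ L_nu=0\text{ for all }n\ge1\},\qquad R_n=2n(h-1)+\frac{|c|}{12}(n^3-n).
\]
The numbers $R_n$, $n\ge1$, are positive, except that $R_1=0$ when $h=1$. For $F\in\cW\cap\cH_h$ define
\[
\mathcal N(F)=
\begin{cases}
\big(\sum_{n\ge1}\|L_nF\|^2/R_n\big)^{1/2},&h\ge2,\\[3pt]
\big(\sum_{n\ge2}\|L_nF\|^2/R_n\big)^{1/2}+(4+72/|c|)^{1/2}\|L_1F\|,&h=1.
\end{cases}
\]
Our aim is the following estimate for $\bar\partial$.

\begin{theorem}\label{hormander}
For every $F\in\cW\cap\cH_h$ there is $F^\circ\in\cO_h$ with $\|F-F^\circ\|\le\mathcal N(F)$.
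\end{theorem}

\subsection{A core for smooth metrics}

Fix $r=r_0+1$. Let $\mathfrak h=H^r(S^1)\oplus\C$ be the Sobolev completion of the complex Virasoro algebra. For $w$ in the algebra, let $L(w)$ be the corresponding linear combination of the $L_n$ and the identity. Let $\cV$ be the space of $u\in L^2$ whose weak derivatives of order at most three are in $L^2$ and for which
\[
\Phi_u:\ w_1\otimes w_2\otimes w_3\longmapsto L(w_1)L(w_2)L(w_3)u
\]
is a Hilbert--Schmidt operator from $\mathfrak h^{\otimes3}$ to $L^2$. Denote its Hilbert--Schmidt norm by $\|u\|_*$, and put $\|u\|_*=\infty$ outside $\cV$. This functional is convex and lower semicontinuous on $L^2$. It is invariant under rotations $\psi$, so the projection onto $\cH_h$ preserves $\cV$. By Lemma~\ref{polynomial}, $\cA\subset\cV$. For $u\in\cV$ and $j\le3$,
\begin{equation}\label{growth}
\|L_{n_1}\cdots L_{n_j}u\|\le C\|u\|_*\prod_i(1+|n_i|)^r .
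\end{equation}

\begin{lemma}\label{heat}
There are $C$ and $r_1$ such that, for $n\ge1$ and $v=\cos n\theta\,\partial_\theta$ or $\sin n\theta\,\partial_\theta$,
\[
\|e^{tL(v)^2}u\|_*\le\exp(Cn^{r_1}t)\,\|u\|_*,\qquad t\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\Lambda_s=\exp(-s\ad_v)$ be the adjoint action on $\mathfrak h$. It transports a vector field by the flow, and adds to the central component the integral of that vector field against a smooth kernel.

If $w$ is a trigonometric polynomial, the degree of $\ad_v^iw$ grows linearly in $i$, and so $\|\ad_v^iw\|_{\mathfrak h}\le C_wC_v^i\,i!$. In the enveloping algebra,
\[
\frac{L(w)L(v)^j}{j!}=\sum_{i+l=j}\frac{L(v)^l}{l!}\,\frac{L((-\ad_v)^iw)}{i!} .
\]
Suppose that $w\mapsto L(w)u$ is bounded on $\mathfrak h$, and let $Y\in\cA$. Write $L(w)^\dagger$ for the formal adjoint. Expanding $U_{-s}L(w)^\dagger Y$ in powers of $s$, we get
\[
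\langle U_su,L(w)^\dagger Y\rangle=\sum_{i,l}\frac{s^{i+l}}{i!\,l!}\big\langle L((-\ad_v)^iw)u,(-L(v))^lY\big\rangle=\langle U_sL(\Lambda_sw)u,Y\rangle .
\]
By \eqref{analytic}, the double series converges absolutely in an interval which depends only on $v$. Thus $L(w)U_su=U_sL(\Lambda_sw)u$. Applying this three times, we obtain $\Phi_{U_su}=U_s\Phi_u\Lambda_s^{\otimes3}$ for $u\in\cV$ and small $s$, and then for all $s$ by the group property. Therefore
\[
y(s):=\|U_su\|_*^2=\operatorname{tr}\big(\Phi_u(\Lambda_s\Lambda_s^*)^{\otimes3}\Phi_u^*\big).
\]

Change variables by the flow in the integral which defines $\|\Lambda_sw\|_{\mathfrak h}^2$. The result is a Hermitian form in $w,w',\dots,w^{(r)}$ and the central component, with coefficients smooth in $(s,\theta)$. Their first two $s$-derivatives at $0$ are fixed polynomials in finitely many derivatives of $v$. Hence $\Lambda_s^*\Lambda_s$ is twice continuously differentiable in operator norm, and its first two derivatives at $0$ are bounded by $C$ times a fixed power of $n$. The same then holds for $\Lambda_s\Lambda_s^*=(\Lambda_{-s}^*\Lambda_{-s})^{-1}$. So
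\[
|y'(s)|+|y''(s)|\le Cn^{r_1}y(s)
\]
at $s=0$, and at every $s$ by the group property.

Finally, $e^{tL(v)^2}u$ is the average of $U_su$ over a centered Gaussian $s$ of variance $2t$. By convexity, $\|e^{tL(v)^2}u\|_*^2$ is at most the corresponding average $\bar y(t)$ of $y$. The derivative $\bar y'(t)$ is the average of $y''$, so $\bar y'\le Cn^{r_1}\bar y$.
\end{proof}

Fix $p=\max(r_1+2,2r+3)\ge5$. For $\varepsilon,\delta\in(0,1]$ put
\[
d_n=n^{3+\varepsilon}+\delta n^p,\qquad \vartheta_n=\delta n^p/d_n\in(0,1).
\]

\begin{proposition}\label{core}
The operator $\Delta=\sum_{n\ge1}L_{-n}L_n/d_n$ on $\cH_h$ is essentially self-adjoint on $\cV\cap\cH_h$. The form domain of its closure is contained in $\cW$ and does not depend on $\delta$. On that domain, the form equals $\sum_{n\ge1}\|L_nu\|^2/d_n$, and
\begin{equation}\label{updown}
\|L_{-n}u\|^2=\|L_nu\|^2+\Big(2nh+\frac{c_L}{12}(n^3-n)\Big)\|u\|^2 .
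\end{equation}
\end{proposition}

\begin{proof}
Let $H$ be the self-adjoint operator of the closed form
\[
\sum_{n\ge1}\frac{\|L(\cos n\theta)u\|^2+\|L(\sin n\theta)u\|^2}{d_n}=\sum_{n\ge1}\frac{\|L_nu\|^2+\|L_{-n}u\|^2}{2d_n},
\]
defined on all $u\in\cW$ for which the sum is finite. This domain does not depend on $\delta$.

The semigroup of a densely defined sum of two closed nonnegative forms is the strong limit of the Trotter products \cite{Kato}. The semigroup of a densely defined increasing limit of closed nonnegative forms is the strong limit of their semigroups \cite{Sim}. Add the terms of the sum one at a time, and use Lemma~\ref{heat} and the lower semicontinuity of $\|\cdot\|_*$. This gives
\[
\|e^{-tH}u\|_*\le\exp\Big(2Ct\sum_nn^{r_1}/d_n\Big)\|u\|_* .
\]
The series converges, so $e^{-tH}$ preserves $\cV$. By \eqref{growth} and \eqref{ibpW}, $\cV$ lies in the domain of $H$, and $H=\sum(L_nL_{-n}+L_{-n}L_n)/(2d_n)$ there. A dense subspace of the domain which is invariant under the semigroup is a core \cite[Theorem X.49]{RS}.

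The operator $H$ commutes with rotations, so $\cV\cap\cH_h$ is a core for its part in $\cH_h$. On this core, \eqref{vir} gives \eqref{updown} and shows that $H-\Delta$ is a finite constant. The identities extend to the form domain because an operator core is a form core.
\end{proof}

From now on $\Delta$ denotes the closure.

\subsection{The Bochner--Kodaira identity}

\begin{proposition}\label{bochner}
There is $C$, independent of $\varepsilon$ and $\delta$, with the following property. For $u$ in the domain of $\Delta$, put $\beta_n=L_nu/d_n$ and
\[
\mathcal B(u)=\|\Delta u\|^2+C\sum_{n\ge1}\Big(\varepsilon+\frac{\vartheta_n}\varepsilon\Big)\frac{\|L_nu\|^2}{d_n} .
\]
Then $\sum_{n\ge1}R_n\|\beta_n\|^2\le\mathcal B(u)$. If $h=1$, then also $\|\beta_1\|^2\le(4+72/|c|)\,\mathcal B(u)$.
\end{proposition}

\begin{proof}
All terms are continuous in the graph norm, so by Proposition~\ref{core} we may assume that $u\in\cV\cap\cH_h$. The sums below run over positive integers. They converge absolutely by \eqref{growth} and the choice of $p$.

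\textbf{(a)} We have $\Delta u=\sum L_{-n}\beta_n$, and $\beta_n$ has weight $h-n$. Write $\|\Delta u\|^2=\sum_{m,n}\langle L_mL_{-n}\beta_n,\beta_m\rangle$ and commute the two operators. By \eqref{vir} and \eqref{ibpW},
\begin{align*}
\|\Delta u\|^2={}&\sum_{k,n}\langle L_k\beta_n,L_n\beta_k\rangle+2\Re\sum_{k,n}(k+2n)\langle L_k\beta_n,\beta_{n+k}\rangle\\
&+\sum_m\Big(2m(h-m)+\frac{c_L}{12}(m^3-m)\Big)\|\beta_m\|^2 .
\end{align*}
Set $M_{kn}=L_k\beta_n+(n+2k)\beta_{n+k}$. The first line on the right equals
\[
\sum_{k,n}\langle M_{kn},M_{nk}\rangle-\sum_{k,n}(n+2k)(k+2n)\|\beta_{n+k}\|^2 .
\]
Moreover,
\[
2m^2+\sum_{k=1}^{m-1}(m+k)(2m-k)=2m+\frac{26}{12}(m^3-m),
\]
which is the expression for the Ricci curvature found in \cite{BR}. Since $c_L-26=|c|$, we obtain
\begin{equation}\label{BK}
\|\Delta u\|^2=\sum_{k,n}\langle M_{kn},M_{nk}\rangle+\sum_mR_m\|\beta_m\|^2 .
\end{equation}

\textbf{(b)} Put $m=k+n$. The relation $[L_k,L_n]u=(k-n)L_mu$ gives
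\[
d_nM_{kn}-d_kM_{nk}=\tau_{kn}\beta_m,\qquad\tau_{kn}=(n+2k)d_n-(k+2n)d_k-(n-k)d_m .
\]
From $\Re\langle\xi,\xi'\rangle\ge-\frac14\|\xi-\xi'\|^2$ we get
\[
\Re\langle M_{kn},M_{nk}\rangle\ge-\frac{\tau_{kn}^2}{4d_kd_n}\|\beta_m\|^2 .
\]
The quantity $\tau_{kn}$ is antisymmetric in $k,n$ and linear in the sequence $d$. Let $k\le n$ and $t=k/m\le1/2$. For the sequence $n^s$ it equals $m^{s+1}\Theta(s,t)$, where
\[
\Theta(s,t)=(1-t)^s(1+t)-t^s(2-t)-(1-2t).
\]
We have $\Theta(3,t)=0$, which is the K\"ahler condition. Also $|\partial_s\Theta(s,t)|\le Ct$ for $s\ge3$. Therefore
\[
|\tau_{kn}|\le Ck(\varepsilon m^{3+\varepsilon}+\delta m^p)\le Ck(\varepsilon+\vartheta_m)d_m .
\]
Since $d_m\le2^pd_n$ and $d_k\ge k^{3+\varepsilon}$, it follows that
\[
\sum_{k+n=m}\frac{\tau_{kn}^2}{4d_kd_n}\le C(\varepsilon+\vartheta_m)^2d_m\sum_{k\ge1}k^{-1-\varepsilon}\le C\Big(\varepsilon+\frac{\vartheta_m}{\varepsilon}\Big)d_m .
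\]
We use this for all terms of \eqref{BK} except $k=n=1$, and find
\begin{equation}\label{BK2}
\|M_{11}\|^2+\sum_mR_m\|\beta_m\|^2\le\mathcal B(u).
\end{equation}

\textbf{(c)} Let $h=1$. Then $\beta_1$ has weight $0$, so $\|L_{-1}\beta_1\|=\|L_1\beta_1\|$. Consider the point $\zeta=\sigma^{-1}(1)$ of the unit circle. It satisfies $\zeta(x\cdot\psi)=\psi^{-1}(\zeta(x))$, so $D_n\zeta=-\zeta^{n+1}$. In particular $D_{-1}\zeta=-1$, and
\[
\beta_1=\zeta L_{-1}\beta_1-L_{-1}(\zeta\beta_1).
\]
Taking the inner product with $\beta_1$ gives $\|\beta_1\|\le2\|L_1\beta_1\|$. As $L_1\beta_1=M_{11}-3\beta_2$ and $R_2=|c|/2$,
\[
\|\beta_1\|^2\le(2\|M_{11}\|+6\|\beta_2\|)^2\le\Big(4+\frac{72}{|c|}\Big)\big(\|M_{11}\|^2+R_2\|\beta_2\|^2\big).
\]
Now apply \eqref{BK2}.
\end{proof}

\subsection{Removing the approximation}

\begin{proof}[Proof of Theorem~\ref{hormander}]
We may assume that $\mathcal N(F)<\infty$. Let $0<\lambda\le1$ and take $\varepsilon=\lambda^2$. Write $\Delta_\delta$ for the operator and $\mathcal Q_\delta$ for its form. Put $u_\delta=(\Delta_\delta+\lambda)^{-1}F$. The spectral theorem gives
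\begin{equation}\label{spectral}
\|\lambda u_\delta\|\le\|F\|,\qquad\mathcal Q_\delta(u_\delta)\le\|F\|^2/\lambda,\qquad\|\Delta_\delta u_\delta\|^2\le\langle F,\Delta_\delta u_\delta\rangle .
\end{equation}

We first show that the frequencies at which $\delta n^p$ matters carry little energy. The number
\[
e(\delta)=\langle F,u_\delta\rangle=\max_u\big(2\Re\langle F,u\rangle-\mathcal Q_\delta(u)-\lambda\|u\|^2\big)
\]
is nonnegative and nondecreasing in $\delta$, so it has a limit as $\delta\downarrow0$. Using $u_\delta$ as a competitor for $e(2\delta)$, we get
\[
e(2\delta)-e(\delta)\ge\mathcal Q_\delta(u_\delta)-\mathcal Q_{2\delta}(u_\delta)\ge\frac12\sum_n\vartheta_n\frac{\|L_nu_\delta\|^2}{d_n} .
\]
We can therefore choose $\delta=\delta(\lambda)$ for which the last sum is at most $\lambda^3$. Write $u$ and $\Delta$ for the corresponding function and operator. By \eqref{spectral},
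\[
\mathcal B(u)\le\|\Delta u\|^2+C\lambda(\|F\|^2+1).
\]

The identity $\langle F,\Delta u\rangle=\sum\langle L_nF,\beta_n\rangle$ holds on the core by \eqref{ibpW}. It extends to the domain of $\Delta$ because $\sum\|L_nF\|^2/d_n<\infty$. By \eqref{spectral} and Proposition~\ref{bochner},
\[
\|\Delta u\|^2\le\sum_n\|L_nF\|\,\|\beta_n\|\le\mathcal N(F)\big(\|\Delta u\|^2+O(\lambda)\big)^{1/2}.
\]
Since $\Delta u=F-\lambda u$, this shows that $\limsup_{\lambda\downarrow0}\|F-\lambda u\|\le\mathcal N(F)$.

Let $F^\circ$ be a weak limit of $\lambda u$ along a sequence $\lambda\downarrow0$. Then $\|F-F^\circ\|\le\mathcal N(F)$. For $n\ge1$, \eqref{spectral} gives $\|L_n(\lambda u)\|^2\le2n^p\lambda\|F\|^2\to0$. By \eqref{updown}, $L_{-n}(\lambda u)$ stays bounded. Hence $F^\circ\in\cO_h$.
\end{proof}

\section{Poincar\'e inequality: proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Holomorphic functions}

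Let $\Hol$ be the closure in $L^2$ of the polynomials in $b_0,b_1,b_2,\dots$. The definition of $\cO_1$ makes sense for all $\kappa\le4$.

\begin{proposition}\label{hol}
For $0<\kappa\le4$ we have $\cO_1\subset\Hol$.
\end{proposition}

\begin{proof}
The $L_n$ preserve spin, so it suffices to consider the space $\cO_{1,j}$ of elements of $\cO_1$ of spin $j$. Let $\pi(j)$ be the dimension of the degree $j$ part of $\C[a]$. It is the number of partitions of $j$, and it is zero for $j<0$. We claim that $\dim\cO_{1,j}\le\pi(j)$.

Put $q_j=q^j$ for $j\ge0$ and $q_j=\bar q^{\,|j|}$ for $j<0$. For $Y,Z\in\C[a]$, the function $q_jY\overline Z$ belongs to $\cW$. By \eqref{Dn}, for $n\ge1$,
\begin{equation}\label{reduce}
L_{-n}(q_jY\overline Z)=q_j(L'_{-n}Y)\overline Z-q_jY\,\overline{D_nZ},\qquad L'_{-n}=L_{-n}+\max(j,0)\,Q_n .
\end{equation}
The $L'_{-n}$ are Kirillov's operators with central charge $c_L\ge25$ and weight $1+\max(j,0)$. So $\C[a]$ is a Verma module for them. Hence every homogeneous $Y$ of positive degree is a sum of terms $L'_{-n}Y_n$ with $\deg Y_n<\deg Y$.

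Let $u\in\cO_{1,j}$. By \eqref{ibpW}, $u$ is orthogonal to the left side of \eqref{reduce}. By induction on $\deg Y$, all the numbers $\langle u,q_jY\overline Z\rangle$ are determined by those with $Y=1$. For homogeneous $Z$, the function $q_j\overline Z$ has weight $1+j-\deg Z$, so $\langle u,q_j\overline Z\rangle=0$ unless $\deg Z=j$. If these last numbers vanish too, then $u\,\overline{q_j}$ is orthogonal to all polynomials in the $a_k$ and $\bar a_k$. It has spin zero, so it is a function of $f$, and therefore $u=0$. This proves the claim.

For $j\ge0$, the polynomials of spin $j$ in the $b_k$ belong to $\cO_{1,j}$ by \eqref{Dn}. They are exactly the polynomials of degree $j$ in the coefficients of $1/g(1/z)\in\mathcal S$. By invariance of the loop measure under inversion, this function has the law of $f$. By Proposition~\ref{ibp}, the $L^2$ inner product on $\C[a]$ is the Shapovalov form, which is nondegenerate. These polynomials thus span a subspace of $L^2$ of dimension $\pi(j)$, which must be all of $\cO_{1,j}$.
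\end{proof}

\subsection{Real functions}

Let $F$ be real with $\E F=0$. Write $F=F_-+F_0+F_+$ according to the sign of the spin. Then $F_+=\overline{F_-}$. Every nonconstant monomial in the $b_k$ has positive spin, so $F_-$ and $F_0$ are orthogonal to $\Hol$. Therefore
\begin{equation}\label{angle}
\Var F=2\|F_-\|^2+\|F_0\|^2\le2\dist(F,\Hol)^2 .
\end{equation}
Now let $\kappa<8/3$ and let $F$ be a differentiable function of $\gamma$, that is, $F\in\cW\cap\cH_1$. Theorem~\ref{hormander} and Proposition~\ref{hol} give $\dist(F,\Hol)\le\mathcal N(F)$. By \eqref{realgrad},
\[
\mathcal N(F)=\Big(\frac{12}{|c|}\E|\nabla F|^2\Big)^{1/2}+\Big(\Big(4+\frac{72}{|c|}\Big)\E|\nabla_1F|^2\Big)^{1/2}.
\]
This proves \eqref{rooted}, and \eqref{poincare} is the case $\nabla_1F=0$.

\subsection{The best constant}

Let $X=a_3-a_2^2$. From \eqref{Dn} we have
\[
L_1X=0,\qquad L_2X=1,\qquad L_{-1}a_2=3a_3,\qquad L_{-2}1=3a_3+(1+c_L/2)X .
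\]
Taking the inner product of the last identity with $X$ gives $1=(1+c_L/2)\|X\|^2$. For the function $1/g(1/z)$ the polynomial $X$ equals $-b_1$. As $\E b_1=0$, we obtain
\[
\Var\Re b_1+\Var\Im b_1=\frac{2}{c_L+2}=\frac2{28+|c|} .
\]
On the other hand, $D_nb_1=0$ for $n\ge1$, so by Lemma~\ref{uniform}
\[
|\nabla\Re b_1|^2+|\nabla\Im b_1|^2=\frac12\sum_{n\ge2}\frac{|D_{-n}b_1|^2}{n^3-n}\le\frac1{12}.
\]
The best constant is thus at least $24/(28+|c|)$. The proof of Theorem~\ref{main} is complete. \qed

\section{Concentration and dynamics}\label{sec:conc}

Suppose that $F$ is real and bounded, and that for every field $v$ and all $x$ and $s$,
\begin{equation}\label{lip}
|F(x\cdot\psi_s)-F(x)|\le K|s|\,\|v\| .
\end{equation}
Then $\|U_sF-F\|=O(s)$, so $F$ is in the domain of the generator of $U_s$. By Proposition~\ref{unitary}, $F$ is differentiable and $D_vF$ is linear in $v$. Almost surely $|D_vF|\le K\|v\|$ for all fields with rational coefficients. Hence $F\in\cH_1$, $\nabla_1F=0$ and $|\nabla F|\le K$. In addition, $\nabla F=0$ almost surely on the set where $F$ attains its maximum or minimum, since there the difference quotients have opposite signs for $s>0$ and $s<0$.

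\begin{proof}[Proof of Theorem~\ref{concentration}]
We follow the argument of M.~Gromov and V.~Milman \cite{GM}. We may take $A$ to be Borel. Put
\[
d_A(x)=\inf\{|\psi|:\ \psi\in\Gamma,\ x\cdot\psi\in A\}\in[0,\infty].
\]
The sets $\{d_A<t\}$ are countable unions of projections of Borel sets, so they are $\PP$-measurable. Let $\mu(t)=\PP[d_A>t]$ and $\ell=2\sqrt{24/|c|}$. For $t\ge0$, the function $F=\min((d_A-t)_+,\ell)/\ell$ satisfies \eqref{lip} with $K=1/\ell$. By \eqref{rooted},
\[
\tfrac12\mu(t+\ell)\le\PP[F=0]\,\PP[F=1]\le\Var F\le\tfrac14\big(\mu(t)-\mu(t+\ell)\big).
\]
Thus $\mu(t+\ell)\le\mu(t)/3$. Since $\mu(0)\le1/2$, iteration gives $\mu(t)\le\frac32e^{-t/\ell}$, and hence also
\begin{equation}\label{tail}
\PP[d_A\ge t]\le\tfrac32\,e^{-t/\ell}.
\end{equation}
If $d_A(x)<\sqrt{2t}$, then $x=x'\cdot\psi$ with $x'\in A$ and $|\psi|<\sqrt{2t}$. By Lemma~\ref{energy}, $I_L(\psi)\le t$. This proves the first part.

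By Lemma~\ref{uniform}, a function $F$ as in the second part satisfies \eqref{lip} with $K=\sqrt2$. It is bounded because $|g-b_0|\le2$ on the circle. The variance bound follows from \eqref{poincare}. The tail bound follows from \eqref{tail}, at distance $t/\sqrt2$, applied to the events $\{F\le m\}$ and $\{F\ge m\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dynamics}]
The form is closed because weak derivatives are closed. Its domain contains the polynomials in $b_k$ and $\bar b_k$, $k\ge1$, which are Lipschitz for the uniform norm. So it is densely defined. Composition with a normal contraction of $\mathbb R$ decreases all difference quotients, so the form is Markovian.

If $F$ is real and $\mathcal E(F)=0$, then $F\in\cO_1$. By Proposition~\ref{hol} and \eqref{angle}, both valid for $\kappa\le4$, $F$ is constant. The two assertions about $P_t$ now follow from the spectral theorem and \eqref{poincare}.
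\end{proof}

\section{Further comments}

Equality can occur in Theorem~\ref{hormander} for every $\kappa<8/3$. Take $h=3$ and $F=L_{-2}1-3L_{-1}a_2$. This function is orthogonal to $\cO_3$. It satisfies $L_2F=R_2$, $L_1F=-3R_1a_2$ and $L_nF=0$ for $n\ge3$. Hence $\|F\|^2=R_2+9R_1\|a_2\|^2=\mathcal N(F)^2$. We do not know the exact constant in \eqref{poincare}.

For $8/3\le\kappa\le4$ we have proved only convergence to equilibrium, without a rate. The curvature term in \eqref{BK} no longer controls the Weil--Petersson norm in this range. A spectral gap would require further use of the terms $M_{kn}$, as in part (c) of the proof of Proposition~\ref{bochner}.

The exponent in the first part of Theorem~\ref{concentration} is of order $\sqrt{t/\kappa}$ for small $\kappa$. It detects fluctuations at their natural scale $t\asymp\kappa$, but it does not contain the large deviation bounds, whose exponent is $t/\kappa$. A logarithmic Sobolev inequality with a constant of order $\kappa$ would give that exponent, up to a factor, for every event $A$. We leave this question open.

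\section{Appendix: integration by parts}

\begin{proof}[Proof of Proposition~\ref{ibp}]
Write a loop separating $0$ from $\infty$ as $e^\rho f(S^1)$. The loop measure $\nu$ is a multiple of the product of $d\rho$ and the law of $f$. Let $\Phi$ be the product of a function in $C_c^\infty(\mathbb R)$ of $\rho$ and a polynomial in the $a_k$ and $\bar a_k$. Let $\partial_V\Phi$ be the complex derivative $\partial/\partial t$, at $t=0$, of $\Phi$ evaluated on the image of the loop under $w\mapsto w+tV(w)$. The infinitesimal restriction formula \cite[Proposition 1.2 and Section 3]{GQW} gives
\[
\int\partial_1\Phi\,d\nu=\int\partial_w\Phi\,d\nu=0,\qquad\int\partial_{1/w}\Phi\,d\nu=-\frac c{12}\int e^{-2\rho}S_2\,\Phi\,d\nu .
\]
Here $-e^{-2\rho}S_2$ is the Schwarzian derivative of $(e^\rho f)^{-1}$ at $0$.

By \eqref{Dn}, the flow of $v$ moves the curve $f(S^1)$ along the vector field $-\sum v_n(p_n(w)+Q_{-n}w)$. Since $p_{-1}=1$ and $p_{-2}=1/w+3a_2$, we have, with $D_n\rho=0$,
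\begin{gather*}
\partial_w=\tfrac12(\partial/\partial\rho-D_0),\qquad-D_{-1}=e^\rho\partial_1+Q_1\partial_w,\\
-D_{-2}=e^{2\rho}\partial_{1/w}+3a_2e^\rho\partial_1+Q_2\partial_w .
\end{gather*}
These relations and $D_{-1}a_2=3a_3-2a_2^2$ determine the derivatives of the coefficients:
\begin{align*}
\partial_1(e^\rho)+\partial_wQ_1&=-a_2-a_2=-Q_1,\\
\partial_{1/w}(e^{2\rho})+3\partial_1(a_2e^\rho)+\partial_wQ_2&=(7a_2^2-4a_3)+(6a_2^2-9a_3)-Q_2=-\tfrac{26}{12}S_2-Q_2 .
\end{align*}
The product rule now gives $-\int D_{-n}\Phi\,d\nu=\int T_n\Phi\,d\nu$ for $n=1,2$.

Thus $\E[L_{-1}X]=\E[L_{-2}X]=0$ for $X\in\cA$ of spin zero. For any other spin this holds because $q/|q|$ is uniform and independent of $f$. By \eqref{vir}, $\E[L_{-n}X]=0$ for all $n\ge1$. Using conjugation for positive indices and rotation invariance for the index $0$, we get $\E[L_nX]=\E[\overline{T_n}X]$ for all $n\in\mathbb Z$. Applied to $X\overline Y$, this is the assertion.
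\end{proof}

\end{document}
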